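\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\bP}{\mathbf P}
\newcommand{\NN}{\mathcal N}\newcommand{\LL}{\mathcal L}\newcommand{\BB}{\mathcal B}
\newcommand{\TT}{\mathcal T}\newcommand{\D}{\mathsf D}\newcommand{\uu}{\mathbf u}
\newcommand{\al}{\alpha}\newcommand{\s}{\sigma}\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}\newcommand{\ld}{\lambda}\newcommand{\ta}{\theta}
\newcommand{\vt}{\vartheta}\newcommand{\kk}{\kappa}\newcommand{\G}{\Gamma}
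\newcommand{\dd}{\partial}\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\cj}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Probabilistic ill-posedness of the cubic NLS]
{Probabilistic ill-posedness of the cubic nonlinear Schr\"odinger equation at and below the probabilistic scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deng, Nahmod, and Yue proved almost sure local well-posedness of the cubic nonlinear Schr\"odinger equation on $\T^d$, $d\ge2$, for Gaussian data of regularity $s>-\frac12$, and conjectured almost sure ill-posedness for $s<-\frac12$. We prove two forms of almost sure ill-posedness in the whole range $s\le-\frac12$. For a generic choice of the variances, the standard smooth approximations diverge on every time interval. For the isotropic data, including the Gaussian free field on $\T^3$, the same happens after an arbitrarily small change of the frequency cutoff. The proof multiplies the data on two lattice hyperplanes by a vanishing renormalization constant. The resulting limiting system has a two-stream instability, which changes the low frequencies in vanishing time according to an explicit random profile. For $s<-1$, we also prove divergence for the isotropic data with the standard truncation of the data.
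\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Since the works of Bourgain \cite{BO96} and Burq and Tzvetkov \cite{BT}, it has been known that dispersive equations can be solved for random data well below the deterministic thresholds. For the periodic nonlinear Schr\"odinger equation (NLS), Deng, Nahmod, and Yue \cite{DNY1} identified a probabilistic critical regularity $s_{\rm pr}$, equal to $-\frac12$ in the cubic case. With their theory of random tensors \cite{DNY2}, they proved that smooth approximations converge almost surely when $s>s_{\rm pr}$. They conjectured \cite[Subsection~1.2]{DNY2} that for $s<s_{\rm pr}$ the approximations almost surely converge on no time interval, and described this problem as out of reach of existing methods.

To our knowledge, no ill-posedness result for NLS has so far detected $s_{\rm pr}$. The pathological approximations in \cite{ST,OOT,CG} are built from concentrating profiles and are governed by the deterministic scaling. Scaling alone does not decide the question: on the ball, well-posedness holds beyond the probabilistic scaling \cite{BCST}.

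Our starting point is the work of Li, Li, Oh, and Tzvetkov \cite{LLOT} on the Benjamin--Bona--Mahony equation, which builds on Hairer \cite{Hairer}. They multiply rough Gaussian data by a vanishing constant, tuned to a divergent sum. The data then disappear in the limit, while their self-interaction survives and changes the equation. See \cite{LLLOT} for a quadratic wave equation and \cite{OT} for the interpretation as probabilistic ill-posedness. We apply this renormalization to the part of the data carried by a \emph{lattice hyperplane}. The relevant sum diverges exactly when $s\le s_{\rm pr}$.

\subsection{Cubic nonlinear Schr\"odinger equation}
Fix $\s\in\{\pm1\}$. On $\T^d=(\mathbb R/2\pi\Z)^d$, consider
\begin{equation}\label{NLS}
i\dd_tu+\Delta u=\s\NN(u),\qquad \NN(u)=|u|^2u,
\end{equation}
and its Galerkin truncation
\begin{equation}\label{NLSN}
i\dd_tu+\Delta u=\s\bP_N\NN(u),
\end{equation}
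where $\bP_N$ projects onto $\{\jb n\le N\}$. Let $\{g_n\}$ be independent standard complex Gaussians, let $e_n=e^{in\cdot x}$, and set
\begin{equation}\label{data}
u_0=\sum_{n\in\Z^d}\frac{g_n}{\jb n^\al}e_n,\qquad s=\al-\frac d2.
\end{equation}
Almost surely, $u_0\in H^{s-\eps}\setminus H^s$ for all $\eps>0$. If $d\ge2$ and $s>-\frac12$, the solutions to the Wick-ordered versions of \eqref{NLS} and \eqref{NLSN} with data $\bP_Nu_0$ converge almost surely in $C([0,T];H^{s-\eps})$ for a random $T>0$ \cite[Theorem~1.1 and Remark~1.4]{DNY2}.

Wick ordering, like any real counterterm $c_N(t)u$, only multiplies the solution by a phase. The following notion therefore covers all such renormalizations.

\begin{definition}
A sequence $\{u_k\}$ of smooth solutions \emph{diverges instantaneously} if there are no $T>0$ and real functions $\omega_k(t)$ such that $u_k$ exists on $[0,T]$ for large $k$ and $e^{i\omega_k}u_k$ converges in $C([0,T];\mathcal D'(\T^d))$.
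\end{definition}

If $\ft u_k(0,0)=c$ for all $k$, such convergence would imply
\begin{equation}\label{crit}
|\ft u_k(t_k,0)|\longrightarrow|c|\qquad\text{whenever } t_k\to0^+.
\end{equation}
We will always violate \eqref{crit}.

We identify a function on $\Z^d$ with its Fourier multiplier. Let $\mathfrak M$ be the set of $\chi:\Z^d\to[0,1]$ tending to $0$ at infinity. It is complete for the supremum metric.

\begin{theorem}\label{THM:1}
Let $d\ge2$ and $s\le-\frac12$. For every $\chi$ in a dense $G_\dl$ subset of $\mathfrak M$, the following holds almost surely. We have $\chi u_0\in H^{s-\eps}\setminus H^s$ for all $\eps>0$, and the solutions to \eqref{NLS} with data $\bP_N\chi u_0$, $N\in2^{\mathbb N}$, diverge instantaneously. So do the solutions to \eqref{NLSN} with these data.
\end{theorem}

The next result concerns the isotropic data \eqref{data} themselves.

\begin{theorem}\label{THM:2}
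Let $d\ge2$, $s\le-\frac12$, and let $\eps_k\in(0,1]$ be any sequence. There are deterministic multipliers $Q^{(k)}$, finitely supported in $\{|n|>k\}$, with $0\le Q^{(k)}\le\eps_k$ and the following property. Almost surely, every subsequence of the solutions to \eqref{NLS} with data $(\bP_k+Q^{(k)})u_0$ diverges instantaneously.
\end{theorem}

These data converge to $u_0$ in $H^{s-\eps}$ almost surely. Both theorems include the critical case $s=-\frac12$, where for $d=3$ the function $u_0$ is the Gaussian free field. For rougher data, the cutoff need not be changed.

\begin{theorem}\label{THM:3}
Let $d\ge1$ and $s<-1$. Almost surely, the solutions to \eqref{NLS} with data $\bP_Nu_0$, $N\in2^{\mathbb N}$, diverge instantaneously.
\end{theorem}

\begin{remark}
The conjecture in \cite{DNY2} is stated for all odd powers, with $\chi\equiv1$ and the scheme \eqref{NLSN}. We do not prove that statement. In the cubic case, we obtain its conclusion in the full range, and at the endpoint, after changing either the variances or the cutoff. For $s<-1$ we obtain it with neither change, for the other canonical scheme of \cite{DNY2}. The positive result of \cite{DNY2} is stated for $\chi\equiv1$ and standard cutoffs, and we do not extend it here. We also make no claim about the $\Phi^4_3$ measure.
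\end{remark}

\subsection{Renormalization on lattice hyperplanes}
Let $d'=d-1\ge1$ and $x=(x_1,x')\in\T\times\T^{d'}$. The expected mass of $u_0$ on the hyperplane $\{n_1=\nu\}$ is $\sum_{\xi\in\Z^{d'}}\jb{(\nu,\xi)}^{-2\al}$. It is infinite if and only if $2\al\le d'$, that is, $s\le-\frac12$. Assume this. For integers $m\ge3$ and $N\ge e^{2m^2}$, put
\begin{gather*}
\nu_1=-\s,\qquad \nu_2=m+\s,\qquad S_j=\{(\nu_j,\xi):e^{-m^2}N\le|\xi|\le N\},\\
C_{j,N}=\Big(\sum_{n\in S_j}\jb n^{-2\al}\Big)^{-\frac12}\les m^{-1}.
\end{gather*}
The bound follows from $\jb n^{-2\al}\ge\jb n^{-d'}$. Define
\begin{equation}\label{Qm}
Q_m=\sqrt m\sum_{j=1}^2C_{j,N}\mathbf 1_{S_j}+m^{-d}\jb m^\al\mathbf 1_{\{(m,0)\}},\qquad 0\le Q_m\les m^{-\frac12}.
\end{equation}
Thus $Q_mu_0$ has expected mass $m$ on each of two hyperplanes. It also contains one small mode $m^{-d}\zeta_me^{imx_1}$, where $\zeta_m=g_{(m,0)}$.

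As $N\to\infty$, the part on the hyperplanes tends weakly to $0$. The limiting dynamics is nevertheless not \eqref{NLS}. It is the system
\begin{equation}\label{SYS}
\begin{cases}
i\dd_tv+\Delta v=\s(|v|^2+2\rho)v,\\
i\dd_t\phi_j+\dd_1^2\phi_j=2\s\big(\rho+[|v|^2]\big)\phi_j,
\end{cases}
\qquad\rho=|\phi_1|^2+|\phi_2|^2,
\end{equation}
where $\phi_j=\phi_j(t,x_1)$, $\phi_j(0)=\sqrt m\,e^{i\nu_jx_1}$, and $[\,\cdot\,]$ denotes the average in $x'$. These two plane waves are unstable, with growth rate close to $2m$. The outcome of the instability is described by the operator
\[
\TT(\tau)=(\dd_1-\tanh\tau)(\dd_1+1)^{-1}.
\]

\begin{theorem}\label{THM:4}
Let $d\ge2$ and $s\le-\frac12$. Let $v_0$ be a trigonometric polynomial of fixed degree, either deterministic or depending on finitely many $g_n$, with $\ft v_0(0)\ne0$ almost surely. Let $u_m$ solve \eqref{NLS} with data $v_0+Q_mu_0$, where $N=N_m$ grows sufficiently fast. Put
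\[
t_m(\tau)=\frac{\log(2m^{d+1})+\tau}{2m}.
\]
Then, for all $R,\eps>0$, the solution exists up to time $t_m(R)$ with probability tending to $1$, and
\[
\sup_{|\tau|\le R}\Big\|e^{4i\s mt_m(\tau)}u_m(t_m(\tau))-\TT\big(\tau+\log|\zeta_m\ft v_0(0)|\big)v_0\Big\|_{H^{-\eps}}\longrightarrow0
\]
in probability. In particular, the rescaled solutions converge in law to $\TT(\tau+\log|\zeta\ft v_0(0)|)v_0$, where $\zeta$ is a standard complex Gaussian independent of $v_0$.
\end{theorem}

Here $u_m(0)\to v_0$ in $H^{-\eps}$ in probability and $t_m(\tau)\to0$. Since $\TT(0)$ annihilates constants, \eqref{crit} fails. Theorems \ref{THM:1} and \ref{THM:2} follow from this.

We derive \eqref{SYS} in Section \ref{SEC:3}. The renormalized data are bounded only in $L^2$, so deterministic stability is not available in general. We replace it by a bootstrap. A weak $L^\infty$ bound makes the solution a Lipschitz function of the Gaussians, and concentration of measure then improves that bound. Section \ref{SEC:4} treats the instability, and Section \ref{SEC:5} concludes. Appendix \ref{SEC:A} proves Theorem \ref{THM:3}.

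\begin{remark}
In \cite{LLOT}, the surviving term is the fluctuation of a quadratic expression, identified by the fourth moment theorem. In \eqref{SYS} it is the mean, which depends on $x_1$ and so is not a counterterm. We use the fourth moment theorem only in Appendix \ref{SEC:A}.

Mean-field equations for random waves go back to Alber \cite{Alber}; see also \cite{CdS}. The instability is of Penrose type \cite{Pen}, and our passage from linear to nonlinear growth is in the spirit of Grenier \cite{Gre}. The hyperbolic secant pulse in Subsection \ref{SUB:pulse} is classical for two-level systems \cite{RZ,BLS}. The special role of hyperplanes in resonance counting is visible in \cite{DNY3}.
\end{remark}

\section{Preliminaries}

\subsection{Notations}
All tori carry normalized measure, and $\jb n=(1+|n|^2)^{1/2}$. We write $A\les B$ for $A\le CB$. The weighted Wiener norms are $\|f\|_{\mathcal A^k}=\sum_n\jb n^k|\ft f(n)|$, and $\mathcal A=\mathcal A^0$. They satisfy
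\begin{equation}\label{tame}
\|fg\|_{\mathcal A^k}\les_k\|f\|_{\mathcal A^k}\|g\|_{\mathcal A}+\|f\|_{\mathcal A}\|g\|_{\mathcal A^k}.
\end{equation}

\subsection{Deterministic tools}
Every equation below is locally well-posed in $\mathcal A$, and in $H^k$ when $k$ exceeds half the dimension. A smooth solution continues as long as one of these norms stays bounded. On compact subintervals of its lifespan, it is the limit of its Galerkin approximations.

\begin{lemma}[\cite{BD}]\label{LEM:Str}
Let $r=2(d'+2)/d'$. If $\ft f$ is supported in a cube of side $R\ge1$ in $\Z^{d'}$, then $\|e^{it\Delta}f\|_{L^r([0,1]\times\T^{d'})}\les_\eps R^\eps\|f\|_{L^2}$ for every $\eps>0$.
\end{lemma}

We also need the Gagliardo--Nirenberg--Moser inequality. For $1<p,r<\infty$, $k\in\mathbb N$, and $\frac1q=\frac1r+\frac{l-1}p<1$,
\begin{equation}\label{Moser}
\|f_1\cdots f_l\|_{W^{k,q}}\les\sum_i\|f_i\|_{W^{k,r}}\prod_{j\ne i}\|f_j\|_{L^p}.
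\end{equation}
It holds uniformly on rectangular tori with periods at least $1$, and it is unaffected by the normalization of the measure.

\subsection{Probabilistic tools}
A polynomial $F$ of degree at most $3$ in Gaussian variables satisfies $\|F\|_{L^q(\Omega)}\les_q\|F\|_{L^2(\Omega)}$ for $q<\infty$. A linear combination of Wick monomials of degree $l$ in $g_n,\cj{g_n}$ has $L^2(\Omega)$ norm at most $\sqrt{l!}$ times the $\ell^2$ norm of its coefficients. See \cite{Jan}.

\begin{lemma}[Gaussian concentration, \cite{Led}]\label{LEM:conc}
Let $g$ be a standard Gaussian vector and $\PP(g\in S)\ge\frac14$. Then $\PP(\operatorname{dist}(g,S)\ge\ld)\le Ce^{-c\ld^2}$, with absolute constants $C,c>0$.
\end{lemma}

\begin{lemma}[fourth moment theorem, {\cite[Theorems 5.2.7 and 6.2.3]{NP}}]\label{LEM:FMT}
Consider a sequence of random vectors whose components are multiple Wiener integrals of fixed orders. Suppose that the covariance matrices converge and that all nontrivial contractions of each kernel with itself tend to $0$. Then the vectors converge in law to a Gaussian vector with the limiting covariance.
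\end{lemma}

\section{Convergence to the limiting system}\label{SEC:3}

Fix $0<T\le1$ and a smooth solution $(v,\phi_1,\phi_2)$ to \eqref{SYS} on $[0,T]$ whose initial data are trigonometric polynomials. For $j=1,2$, let
\begin{equation}\label{zj}
z_j(t,y)=\sum_{\xi\in\Z^{d'},\,|\xi|\le N}\varpi_j(\xi)g_{j,\xi}\,e^{i(\xi\cdot y-|\xi|^2t)},\qquad
\sum_\xi\varpi_j(\xi)^2=1,\quad|\varpi_j|\le C_0N^{-\frac{d'}2}.
\end{equation}
The real weights $\varpi_j$ may depend on $N$, and $g=\{g_{j,\xi}\}$ is a standard complex Gaussian vector. In this section, implicit constants may depend on $v,\phi_j,C_0$, and $N$ is large.

\begin{proposition}\label{PROP:MF}
With probability tending to $1$ as $N\to\infty$, the solution $u$ to \eqref{NLS} with data $v(0)+\sum_j\phi_j(0,x_1)z_j(0,x')$ exists on $[0,T]$ and
\[
\Big\|u-v-\sum_j\phi_j(t,x_1)z_j(t,x')\Big\|_{C([0,T];L^2)}\le N^{-\frac14}.
\]
\end{proposition}

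\subsection{Two-scale formulation}
As in geometric optics, we treat the fast variable as independent. On $\X=\T^d_x\times\T^{d'}_y$, consider
\begin{equation}\label{lift}
(i\dd_t+\LL)\uu^*=\s\NN(\uu^*),\qquad\LL=\dd_1^2+(\nabla_{x'}+\nabla_y)^2.
\end{equation}
If $\uu^*$ is a smooth solution, then $\uu^*(t,x,x')$ solves \eqref{NLS}. Set
\[
Z=\sum_j\phi_j(t,x_1)z_j(t,y),\qquad U=v(t,x)+Z,\qquad\D=(\nabla_x,N^{-1}\nabla_y).
\]
The law of $U$ is invariant under translations in $y$. We have $\E|Z|^2=\rho$ and $\E Z^2=0$. By \eqref{SYS}, $(i\dd_t+\LL)U=\s(\NN(U)-\mathcal R)$, where
\[
\mathcal R=2\big(|v|^2-[|v|^2]\big)Z+v^2\cj Z+2(|Z|^2-\rho)v+Z^2\cj v+(|Z|^2-2\rho)Z.
\]
Let $W=-i\s\int_0^te^{i(t-t')\LL}\mathcal R\,dt'$, so that
\begin{equation}\label{UW}
(i\dd_t+\LL)(U+W)=\s\NN(U).
\end{equation}
Put $p=d'+2$ and take $r$ as in Lemma \ref{LEM:Str}. Then $\frac1{r'}=\frac1r+\frac2p$.

\begin{lemma}\label{LEM:sto}
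For each $\mu>0$ there is $\gamma>0$ with the following property. For any $\eps>0$ and $\ell\in\mathbb N$, with probability tending to $1$,
\begin{gather*}
\|\D^aU\|_{L^\infty}\le N^\eps,\qquad\|\D^aW\|_{L^\infty}\le N^{-\frac12+\eps}\qquad(|a|\le\ell),\\
\big\|(|U|^2-\mu\log N)_+\big\|_{L^{p/2}}\le N^{-\gamma}.
\end{gather*}
All norms are over $[0,T]\times\X$.
\end{lemma}

\begin{proof}
At each point, $U$ is Gaussian with bounded mean and variance. Hence $\E(|U|^2-\mu\log N)_+^{p/2}\les N^{-c}$, and Markov's inequality gives the last bound.

The function $\mathcal R$ is a finite sum of terms, each a smooth coefficient $c(t,x)=\sum_nc_n(t)e_n$ times a Wick product of $l\in\{1,2,3\}$ factors $z_j$ or $\cj{z_j}$. Let $\iota_i=-1$ for conjugated factors and $\iota_i=1$ otherwise. The phase in the Duhamel integral is
\[
\Phi=n_1^2+\Big|n'+\sum_{i=1}^l\iota_i\xi_i\Big|^2-\sum_{i=1}^l\iota_i|\xi_i|^2.
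\]
This is an integer-valued polynomial of degree at most two in $(\xi_1,\dots,\xi_l)$. It is constant only if $l=1$, $\iota_1=1$, and $n'=0$. In that case $c=2(|v|^2-[|v|^2])\phi_j$, so $c_n=0$. Otherwise, each level set of $\Phi$ contains $O(N^{ld'-1})$ points with $|\xi_i|\le N$, uniformly in $n$.

Integrating by parts in time, we see that the contribution of $c_n$ to $\D^aW(t,x,y)$ has second moment
\[
\les\jb n^{2|a|}\|c_n\|_{C^1}^2N^{-ld'}\sum_{|\xi_i|\le N}\jb\Phi^{-2}\les\jb n^{2|a|}\|c_n\|_{C^1}^2N^{-1}.
\]
Summing in $n$ gives $\|\D^aW\|_{L^2(\Omega)}\les N^{-1/2}$ at each point. Also $\|\D^aU\|_{L^2(\Omega)}\les1$, and the first derivatives in $(t,x,y)$ of both functions are $O(N^2)$ in $L^2(\Omega)$. The same bounds hold in $L^q(\Omega)$. We conclude by Markov's inequality and $\|f\|_{L^\infty}\les\|f\|_{L^q}^{1-2d/q}\|f\|_{W^{1,q}}^{2d/q}$, with $q$ large.
\end{proof}

\subsection{A linear estimate}
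Let $K=N^{\eps_0}$, with $\eps_0\in(0,1)$ chosen below. Let $\Pi$ be the projection onto
\[
\BB=\{(n,\xi):|n|_\infty\le K,\ |\xi|_\infty\le KN\}.
\]

\begin{lemma}\label{LEM:lin}
Let $I=[0,T']\subset[0,1]$, $\ld\ge1$, and $\Pi^*\in\{\Pi,\mathrm{Id}\}$. Suppose that $A,B$ have Fourier support in $\BB+\BB$ and
\[
|A|+|B|\le\ld+Y,\qquad Y\ge0,\qquad\|Y\|_{L^{p/2}(I\times\X)}\le K^{-3d}.
\]
Let finitely many smooth functions $h_a$ satisfy
\[
(i\dd_t+\LL)h_a=\Pi^*(Ah_a+B\cj{h_a})+G_a+F_a+\Pi F_a',
\]
where $\sum_a\|G_a(t)\|_{L^2}\le\sum_a\|h_a(t)\|_{L^2}$. Then, for $N\ge N_0(d,\eps_0)$,
\[
\sum_a\big(\|h_a\|_{L^\infty L^2}+K^{-d}\|\Pi h_a\|_{L^r}\big)
\le C_*e^{C_*\ld}\sum_a\big(\|h_a(0)\|_{L^2}+\|F_a\|_{L^1L^2}+K^d\|F_a'\|_{L^{r'}}\big),
\]
where $C_*$ depends only on $d$.
\end{lemma}

\begin{proof}
Tile the frequency lattice by translates $\mathfrak c$ of $\BB$. The projections $\Pi_{\mathfrak c}$ are uniformly bounded on $L^{r'}$. On the $n$th mode in $x$, the group $e^{it\LL}$ is $e^{it\Delta_y}$ conjugated by a modulation, up to a phase. Apply Lemma \ref{LEM:Str} and sum over the $O(K^d)$ values of $n$ by Cauchy--Schwarz. For large $N$, this gives $\|e^{it\LL}\Pi_{\mathfrak c}f\|_{L^r}\le K^d\|\Pi_{\mathfrak c}f\|_{L^2}$. Define
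\[
\|h\|_S=\|h\|_{L^\infty L^2}+K^{-d}\Big(\sum_{\mathfrak c}\|\Pi_{\mathfrak c}h\|_{L^r}^2\Big)^{\frac12}.
\]
By duality and the Christ--Kiselev lemma \cite{CK}, a solution to $(i\dd_t+\LL)h=F+F'$ on a subinterval starting at $t_0$ obeys
\[
\|h\|_S\les_d\|h(t_0)\|_{L^2}+\|F\|_{L^1L^2}+K^d\Big(\sum_{\mathfrak c}\|\Pi_{\mathfrak c}F'\|_{L^{r'}}^2\Big)^{\frac12}.
\]

Split $A=A_0+A_1$ with $|A_0|\le\ld$ and $|A_1|\le Y$. Apply to both parts a de la Vall\'ee Poussin operator equal to the identity on $\BB+\BB$. We may then assume that $\|A_0\|_{L^\infty}\les_d\ld$, that $\|A_1\|_{L^{p/2}}\les_dK^{-3d}$, and that $\ft{A_1}$ is supported in a fixed dilate of $\BB$. Split $B$ in the same way.

Each tile of $A_1h+B_1\cj h$ now involves boundedly many tiles of $h$, and conversely. By H\"older's inequality, this term contributes $O(K^{-d})\|h\|_S$. On an interval of length $c/\ld$, the terms containing $A_0,B_0,G_a$ contribute $O(c)\sum_a\|h_a\|_S$. We absorb these contributions and iterate over $O(\ld)$ intervals.
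\end{proof}

\subsection{Proof of Proposition \ref{PROP:MF}}
Choose, in this order,
\[
\ta=\frac1{10p},\qquad\mu=\frac\ta{50C_*},\qquad\gamma\text{ from Lemma \ref{LEM:sto}},\qquad\eps_0=\frac{\min(\gamma,\ta)}{4d}.
\]
With $\ld=10\mu\log N$, both $C_*e^{C_*\ld}$ and $K^d$ are at most $N^{\ta/4}$. An integer $k=k(d,\eps_0)$ will be fixed in Step 4.

Let $\wt U=\Pi(U+W)$. Then $\wt U(0)=U(0)$, and \eqref{UW} gives
\[
(i\dd_t+\LL)\wt U=\s\Pi\NN(\wt U)+\mathcal E,\qquad\mathcal E=\s\Pi\big(\NN(U)-\NN(\wt U)\big).
\]
For $|a|\le k$ and $\ell>k+d$, Cauchy--Schwarz gives
\[
\|\D^a(1-\Pi)f\|_{L^\infty}\les N^{d'/2}K^{d+k-\ell}\max_{|c|\le\ell}\|\D^cf\|_{L^2}.
\]
Let $E_N$ be the event of Lemma \ref{LEM:sto}, with $\ell$ large and $\eps$ small. On $E_N$, for $|a|\le k$,
\begin{equation}\label{good}
\|\D^a\wt U\|_{L^\infty}\le K^{\frac18},\qquad\|\D^a(\wt U-U)\|_{L^\infty}\le N^{-0.45},\qquad\|\D^a\mathcal E\|_{L^\infty L^2}\le N^{-0.4}.
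\end{equation}
Let $\uu=\uu(g)$ solve the finite-dimensional system
\[
(i\dd_t+\LL)\uu=\s\Pi\NN(\uu),\qquad\uu(0)=U(0).
\]
It conserves mass and is therefore global. Put $w=\uu-\wt U$ and
\[
\Omega_t=E_N\cap\{\|\uu\|_{L^\infty([0,t]\times\X)}\le2N^\ta\}.
\]

\smallskip\noindent
$\bullet$ {\bf Step 1: stability on $\Omega_t$.}
We use the identity
\[
\NN(f)-\NN(f')=(|f|^2+|f'|^2)(f-f')+ff'\,\cj{(f-f')}.
\]
For $f=\wt U+w$ and $f'=\wt U+w'$, the moduli of the two coefficients have sum at most $9|U|^2+1+5|w|^2+5|w'|^2$. They therefore satisfy the hypotheses of Lemma \ref{LEM:lin} whenever $w,w'$ lie in the range of $\Pi$ and have $L^\infty L^p$ norms at most $N^{-5\ta}$.

On $\Omega_t$, we have $|w|\le3N^\ta$. As long as $\|w\|_{L^\infty L^2}\le N^{-1/3}$, interpolation gives $\|w\|_{L^\infty L^p}\le3N^{\ta-2/(3p)}\le N^{-5\ta}$. Lemma \ref{LEM:lin}, with $w'=0$, then improves the $L^2$ bound to $N^{\ta/4-0.4}$. By continuity,
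\begin{equation}\label{wsmall}
\|w\|_{L^\infty L^2}\le N^{-\frac13},\qquad\|w\|_{L^\infty L^p}\le N^{-5\ta}\qquad\text{on }[0,t].
\end{equation}

Now let $g,g'\in\Omega_t$. By \eqref{zj}, the corresponding data differ by $O(N^{-d'/2}|g-g'|)$ in $L^2$. Apply Lemma \ref{LEM:lin} to the difference of the solutions, and then Bernstein's inequality, whose constant is $|\BB|^{1/2}\les K^{d-1/2}N^{d'/2}$. The powers $N^{\pm d'/2}$ cancel, and we obtain
\begin{equation}\label{Lip}
\|\uu(g)-\uu(g')\|_{L^\infty([0,t]\times\X)}\le N^{\frac\ta2}|g-g'|.
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 2: $\PP(\Omega_T)\to1$.}
The law of $\uu$ is invariant under translations in $y$. Bernstein's inequality in $x$ and conservation of mass thus give, at every point,
\[
\E|\uu(t,x,y)|^2=\E\int|\uu(t,x,y')|^2dy'\les K^d.
\]
Suppose that $\PP(\Omega_t)\ge\frac12$. Then $\Omega_t\cap\{|\uu(t,x,y)|\le N^{\ta/2}\}$ has probability at least $\frac14$. By Lemma \ref{LEM:conc}, $g$ lies within distance $N^{\ta/4}$ of this set, except with probability $C\exp(-cN^{\ta/2})$. For such $g\in\Omega_t$, \eqref{Lip} yields $|\uu(t,x,y)|\le N^\ta$.

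On $E_N$, conservation of mass and the equation show that $\uu$ is $N^{C_1}$-Lipschitz on $[0,T]\times\X$, with $C_1=C_1(d)$. Apply the preceding bound on an $N^{-C_1-1}$-net of $\X$. For $t\le t'\le\min(T,t+N^{-C_1-1})$, we get
\[
\PP(\Omega_{t'})\ge\PP(\Omega_t)-N^C\exp(-cN^{\ta/2}).
\]
Since $\Omega_0=E_N$, polynomially many iterations prove the claim. We work on $\Omega_T$ from now on.

\smallskip\noindent
$\bullet$ {\bf Step 3: the truncation error.}
Let $\bar\D=K^{-1/2}\D$ and $h_a=\bar\D^aw$ for $|a|\le k$. We have
\[
(i\dd_t+\LL)w=\s\Pi\big(2|\wt U|^2w+\wt U^2\cj w+\mathcal Q\big)-\mathcal E,\qquad\mathcal Q=2\wt U|w|^2+\cj{\wt U}w^2+|w|^2w.
\]
Apply $\bar\D^a$. By \eqref{good}, the linear terms in which a derivative falls on $\wt U$ have coefficients $O_k(K^{-1/4})$. We take them as $G_a$.

The components of $\bar\D$ are ordinary derivatives on a dilated torus. Hence \eqref{Moser}, \eqref{good}, and \eqref{wsmall} give
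\[
\|\bar\D^a\mathcal Q\|_{L^{r'}}\les_kK^{\frac18}N^{-5\ta}\sum_{|c|\le k}\|h_c\|_{L^r}.
\]
For the quadratic terms, \eqref{Moser} gives a spatial exponent larger than $r'$, which suffices. The left-hand side $X$ in Lemma \ref{LEM:lin} therefore satisfies
\[
X\les_kN^{\frac\ta4}\big(N^{-0.4}+K^{2d+\frac18}N^{-5\ta}X\big),
\]
so $X\le1$.

By Bernstein's inequality, $\|\bar\D^a\uu\|_{L^\infty}\les N^d$ for $|a|\le k$. Outside $\BB$, some component of the symbol of $\bar\D$ has modulus at least $K^{1/2}$. Since $\NN(\uu)$ has frequencies $O(N^2)$,
\begin{equation}\label{tail}
\|(1-\Pi)\NN(\uu)\|_{L^\infty H^d}\les_kN^{5d}K^{-\frac k2}.
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 4: removal of the truncation.}
Write the solution to \eqref{lift} with data $U(0)$ as $\uu^*=\uu+h$. Then $h(0)=0$ and
\[
(i\dd_t+\LL)h=\s\big(2|\uu|^2h+\uu^2\cj h\big)+\s\big(2\uu|h|^2+\cj\uu h^2+|h|^2h\big)+\s(1-\Pi)\NN(\uu).
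\]
The space $H^d(\X)$ is an algebra, since $\dim\X=2d-1$. Apply Lemma \ref{LEM:lin}, with $\Pi^*=\mathrm{Id}$, successively to the derivatives of $h$ of order $0,1,\dots,d$. Place the lower order terms in $F_a$, using $\|\uu\|_{L^\infty W^{d,\infty}}\le N^{C(d)}$. With \eqref{tail}, we obtain
\[
\|h\|_{L^\infty H^d}\le N^{C_2}\big(\|h\|_{L^\infty H^d}^2+\|h\|_{L^\infty H^d}^3+C_kK^{-\frac k2}\big),\qquad C_2=C_2(d).
\]
Fix $k$ with $\eps_0k\ge4C_2+4$. By continuity, $\uu^*$ exists on $[0,T]$ and $\|h\|_{L^\infty H^d}\le N^{-C_2-1}$.

Finally, restrict $\uu^*-U=h+w+(\wt U-U)$ to $y=x'$. The first and last terms are $O(N^{-0.45})$ uniformly. Expanding $w$ in its $O(K^d)$ modes in $x$ bounds its restriction in $L^2(\T^d)$ by $CK^{d/2}N^{-1/3}$. This proves the proposition. \qed

\section{On the limiting system}\label{SEC:4}

This section is deterministic. Fix $R\ge1$ and a trigonometric polynomial $v_0$ with $\ft v_0(0)\ne0$. Constants may depend on both. For $\eta\in\mathbb C$ with $m^{-d-1}\le|\eta|\le m^{-1}$, consider \eqref{SYS} with data
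\begin{equation}\label{sysdata}
v(0)=v_0+\eta e^{imx_1},\qquad\phi_j(0)=\sqrt m\,e^{i\nu_jx_1}.
\end{equation}
Set $\beta=\eta\,\cj{\ft v_0(0)}/m$ and $\tau_*=\log(2/|\beta|)$.

\begin{proposition}\label{PROP:inst}
For large $m$, the solution is smooth for $0\le2mt\le\tau_*+R$. For every $\eps>0$, uniformly in such $t$ and in $\eta$,
\[
\big\|e^{4i\s mt}v(t)-\TT(2mt-\tau_*)v_0\big\|_{H^{-\eps}}\longrightarrow0\qquad(m\to\infty).
\]
\end{proposition}

Let $\tau=2mt$. Throughout, $0\le\tau\le\tau_*+R\le(d+3)\log m$. We write $\|\cdot\|=\|\cdot\|_{\mathcal A}$ and
\[
\dl=m^{-\frac1{10}},\qquad\G(\tau)=|\beta|e^\tau\les1,\qquad\vt=m\big(x_1-\tfrac\tau2\big).
\]
Substitute
\[
v=e^{-4i\s mt}V,\qquad\phi_j=\sqrt m\,e^{i(\nu_jx_1-\nu_j^2t-4\s mt)}(1+f_j).
\]
With $H_\nu=-(\dd_1^2+2i\nu\dd_1)/(2m)$ and $q=\sum_j(|1+f_j|^2-1)$, the system becomes
\begin{equation}\label{fV}
\begin{aligned}
i\dd_\tau f_j&=H_{\nu_j}f_j+\s\big(q+\tfrac1m[|V|^2]\big)(1+f_j),\\
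i\dd_\tau V&=-\tfrac1{2m}\Delta V+\s\big(q+\tfrac1{2m}|V|^2\big)V.
\end{aligned}
\end{equation}
We abbreviate the first line as $i\dd_\tau f=Lf+\mathcal M(f)+\frac\s m[|V|^2](1+f)$. Here $(Lf)_j=H_{\nu_j}f_j+2\s\Re(f_1+f_2)$, and $\mathcal M$ collects the quadratic and cubic terms.

\subsection{The linearized equation}
For an integer $\kk\ge0$, let
\[
y=\big(\ft f_1(\kk),\ \cj{\ft f_1(-\kk)},\ \ft f_2(\kk),\ \cj{\ft f_2(-\kk)}\big).
\]
The equation $i\dd_\tau f=Lf$ reads $iy'=(\Lambda+E)y$, where $E=\s(1,-1,1,-1)^{\mathsf T}(1,1,1,1)$ and
\[
\Lambda=\operatorname{diag}(\ld_1,\dots,\ld_4)=\frac\kk{2m}\operatorname{diag}(2\nu_1+\kk,\ 2\nu_1-\kk,\ 2\nu_2+\kk,\ 2\nu_2-\kk).
\]
Denote its flow by $S_\kk(\tau)$.

\begin{lemma}\label{LEM:S}
{\rm(i)} If $\kk\le\dl^{-1}$, then $|S_\kk(\tau)|\les1+\tau$.

\noindent{\rm(ii)} For all $\kk$, we have $|S_\kk(\tau)|\les e^\tau$.

\noindent{\rm(iii)} If $\kk>\frac m2$, then $S_\kk=S^0_\kk+O(\dl(1+\tau)e^\tau)$. Here $S_\kk^0$ is the flow obtained by keeping in $E$ only the diagonal blocks $\{1,4\},\{2\},\{3\}$. Moreover, $|S^0_{m-k}(\tau)|\les_ke^{9\tau/10}$ for each fixed integer $k\ne0$.
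\end{lemma}

\begin{proof}
If $\kk\le\dl^{-1}$, a change of size $O(m^{-4/5})$ in $\Lambda$ makes $\ld_1=\ld_2$ and $\ld_3=\ld_4$. For the changed system, $|y_1+y_2|$ and $|y_3+y_4|$ are conserved, so the flow is $O(1+\tau)$. Duhamel's formula gives (i).

If $\dl^{-1}<\kk\le\frac m2$, use the blocks $\{1,2\},\{3,4\}$. Their frequencies are separated by $\ld_4-\ld_1=\kk(m+2\s-\kk)/m\ge\kk/3$. If $\kk>\frac m2$, use the blocks in (iii). These are separated by at least $m/4$, because
\[
\ld_1-\ld_2=\ld_3-\ld_4=\frac{\kk^2}m,\qquad\ld_3-\ld_1=\ld_4-\ld_2=\frac{\kk(m+2\s)}m.
\]
In both cases, let $E^0$ be the block diagonal part of $E$. Put $J_{ab}=E_{ab}/(\ld_b-\ld_a)$ for $a,b$ in different blocks, and $J_{ab}=0$ otherwise. Then $J=O(\dl)$ and
\[
(1+J)^{-1}(\Lambda+E)(1+J)=\Lambda+E^0+O(\dl).
\]
Each $2\times2$ block of $E^0$ equals $\s\left(\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right)$, whose anti-Hermitian part has norm $1$. So the flow of $\Lambda+E^0$ has norm at most $e^\tau$. This gives (ii) and the first claim in (iii).

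For $\kk=m-k$, the block $\{1,4\}$ of $\Lambda+E^0$ is a real scalar plus
\[
\begin{pmatrix}-k/2&\s\\-\s&k/2\end{pmatrix}+O_k(m^{-1}).
\]
The displayed constant matrix has eigenvalues $\pm\sqrt{k^2/4-1}$. For $k\ne0$, their imaginary parts are at most $\frac{\sqrt3}2<\frac9{10}$.
\end{proof}

We first show that $v_0$ alone does not excite the instability.

\begin{lemma}\label{LEM:0}
The solution $(f^0,V^0)$ to \eqref{fV} with data $(0,v_0)$ satisfies $\|f^0\|+\|V^0-v_0\|\le m^{-1/2}$.
\end{lemma}

\begin{proof}
Assume this bound on an initial interval. Let $k=10(d+4)$ and $X=\|f^0\|_{\mathcal A^k}+m^{-1/2}\|V^0\|_{\mathcal A^k}$. By \eqref{tame} and Lemma \ref{LEM:S}\,(ii),
\[
X(\tau)\les1+m^{-\frac12}\int_0^\tau e^{\tau-\tau'}X(\tau')\,d\tau'.
\]
Hence $X\les e^\tau\le m^{d+3}$, and the frequencies above $\dl^{-1}$ contribute $O(m^{-1})$ to $\|f^0\|$. For the other frequencies, use Lemma \ref{LEM:S}\,(i) and the fact that the forcing is $O(m^{-1})$ in $\mathcal A$. We obtain $\|f^0\|\les m^{-1}\log^2m$, and then $\|V^0-v_0\|\les m^{-1}\log^3m$. This closes the bootstrap.
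\end{proof}

\subsection{An explicit pulse}\label{SUB:pulse}
For $k\in\Z$, define
\[
\psi=\frac\beta{|\beta|}\operatorname{sech}(\tau-\tau_*),\qquad a_k=\frac{ik-\tanh(\tau-\tau_*)}{1+ik},\qquad b_k=\frac{-i\s\psi}{1+ik}.
\]
Then $|\psi|\le\G$ and $|a_k-1|\le\G^2$. Direct computation gives
\begin{equation}\label{ab}
\begin{gathered}
ia_k'=\s\cj\psi b_k,\qquad ib_k'=kb_k+\s\psi a_k,\\
|a_k|^2+|b_k|^2=1,\qquad b_{-\s}\cj{a_{-\s}}-b_\s\cj{a_\s}=\psi.
\end{gathered}
\end{equation}
Set
\begin{align*}
\Theta_k&=a_k+b_ke^{i\vt}-\tfrac\s m\big(\psi b_ke^{2i\vt}+\cj\psi a_ke^{-i\vt}\big),\\
\Theta'&=\cj{a_\s}-\cj{b_\s}e^{-i\vt}-\tfrac\s m\big(\psi\cj{a_\s}e^{i\vt}-\cj\psi\,\cj{b_\s}e^{-2i\vt}\big).
\end{align*}
On $e^{il\vt}$, the operator $i\dd_\tau-H_k$ acts as multiplication by $-\frac m2l(l-1)-kl$, and $i\dd_\tau-H_{m+\s}$ acts as multiplication by $-\frac m2l(l+1)-\s l$. With $q^*=2\Re(\psi e^{i\vt})$, the first line of \eqref{ab} therefore gives
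\begin{equation}\label{Theta}
\begin{aligned}
(i\dd_\tau-H_k)\Theta_k&=\s q^*\Theta_k+O_k(\G/m),\\
(i\dd_\tau-H_{m+\s})\Theta'&=\s q^*\Theta'+O(\G/m)
\end{aligned}
\end{equation}
in $\mathcal A$. The second line gives $|\Theta_{-\s}|^2+|\Theta'|^2-2=q^*+O(\G/m)$. Thus $f^*=(\Theta_{-\s}-1,\Theta'-1)$ satisfies
\begin{equation}\label{fstar}
\|f^*\|\les\G,\qquad i\dd_\tau f^*=Lf^*+\mathcal M(f^*)+O(\G/m).
\end{equation}

The next lemma says that the small mode in \eqref{sysdata} launches exactly this pulse.

\begin{lemma}\label{LEM:seed}
Let $F_1=F_2=\frac{2\s}m\Re\big(\eta e^{i\vt}\cj{[v_0]}\big)$. The solution to $i\dd_\tau h^0=Lh^0+F$, $h^0(0)=-f^*(0)$, satisfies
\[
\|h^0(\tau)\|\les\G(\tau)\big(e^{-\tau/10}+\dl\log m\big).
\]
\end{lemma}

\begin{proof}
The forcing has size $O(|\beta|)$ and involves only finitely many frequencies $\kk=m-k$. Up to $O(|\beta|/m)$, the only nonzero coordinates of $f^*(0)$ are $(y_1,y_4)=\frac\beta2(1-i\s,1+i\s)$ at $\kk=m$. By Lemma \ref{LEM:S}, it suffices to treat the block $\{1,4\}$ of $S^0_m$. There, $(Y_1,Y_4)=e^{im\tau/2}(y_1,y_4)$ solves
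\[
iY_1'=\s(Y_4+\beta),\qquad iY_4'=-\s(Y_1+\beta),\qquad(Y_1,Y_4)(0)=-\tfrac\beta2(1-i\s,1+i\s).
\]
The solution is $-\beta(1,1)+\frac\beta2e^{-\tau}(1+i\s,1-i\s)$, which is $O(|\beta|)$.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:inst}}
Write
\[
f=f^0+f^*+h,\qquad V=V^0+\eta e^{i\vt}+\wt V.
\]
Assume on an initial interval that $\|h\|+\int_0^\tau\|h\|\le1$ and $\|V\|\le m^{1/4}$. Let $q^0$ be the function $q$ associated with $f^0$. Then
\[
\|q-q^0\|\les\G+\|h\|,\qquad\|q\|\les m^{-\frac12}+\G+\|h\|,\qquad\int_0^\tau\|q\|\les1.
\]
Gronwall's inequality in \eqref{fV} gives $\|V\|\les1$. Since $\eta e^{i\vt}$ solves the free equation, it also gives
\[
\|\wt V\|\les\G+\int_0^\tau\|h\|+|\eta|m^{-\frac12}\tau.
\]
Moreover, by Lemma \ref{LEM:0},
\begin{gather*}
|V|^2-|V^0|^2=2\Re(\eta e^{i\vt}\cj{v_0})+O\big(|\eta|m^{-\frac12}+\|\wt V\|\big),\\
\|\mathcal M(f)-\mathcal M(f^0)-\mathcal M(f^*)\|\les m^{-\frac12}\G+\big(m^{-\frac12}+\G+\|h\|\big)\|h\|.
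\end{gather*}
Using \eqref{fstar} and $|\eta|/m\les\G$, we find that $h(0)=-f^*(0)$ and
\[
i\dd_\tau h=Lh+F+O\Big(\dl\G+(\dl+\G+\|h\|)\|h\|+\frac1m\int_0^\tau\|h\|\Big).
\]
Let $X=\|h\|/\G$. Lemmas \ref{LEM:S}\,(ii) and \ref{LEM:seed} yield
\[
X(\tau)\les e^{-\tau/10}+\dl\log m+\int_0^\tau(\dl+\G+\|h\|)X\,d\tau'.
\]
A first application of Gronwall's inequality gives $X\les1$, that is, $\|h\|\les\G$. We may then replace the kernel by $\G$. Since $\int_0^\tau\G(\tau')e^{-\tau'/10}d\tau'\les e^{-\tau/10}$, a second application gives $X\les e^{-\tau/10}+\dl\log m$. Hence
\[
\|h\|+\int_0^\tau\|h\|\les|\beta|^{\frac1{10}}+\dl\log m=o(1).
\]
This closes the bootstrap on $[0,\tau_*+R]$ and shows that $\int\|q-q^*\|\,d\tau=o(1)$.

Finally, let $V^*=\sum_n\ft v_0(n)e_n\Theta_{n_1}$. By \eqref{Theta}, both $V$ and $V^*$ solve $i\dd_\tau V=-\frac1{2m}\Delta V+\s q^*V$ up to errors that are $o(1)$ in $L^1_\tau\mathcal A$. Their initial values differ by $o(1)$. Since $\int\|q^*\|\,d\tau\les1$, we get $\|V-V^*\|=o(1)$. The terms of $V^*$ containing $\vt$ are $O(m^{-\eps})$ in $H^{-\eps}$, and the remaining part is
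\[
\sum_n\ft v_0(n)a_{n_1}e_n=\TT(\tau-\tau_*)v_0.
\]
This proves the proposition. \qed

\section{Proofs of Theorems \ref{THM:4}, \ref{THM:2}, and \ref{THM:1}}\label{SEC:5}

\begin{proof}[Proof of Theorem \ref{THM:4}]
Take $\eta=m^{-d}\zeta_m$ in \eqref{sysdata}. By \eqref{Qm},
\[
v_0+Q_mu_0=v(0)+\sum_j\phi_j(0,x_1)z_j(0,x'),
\]
with $\varpi_j(\xi)=C_{j,N}\jb{(\nu_j,\xi)}^{-\al}\mathbf 1_{S_j}(\nu_j,\xi)$. These weights satisfy \eqref{zj} with $C_0$ independent of $N$. For large $m$, the $z_j$ are independent of $(v_0,\zeta_m)$.

Condition on $(v_0,\zeta_m)$, and apply Proposition \ref{PROP:MF} and dominated convergence. If $N=N_m$ is large enough, then for each integer $1\le R\le m$ the following event has probability at most $\frac1m$: the solution to \eqref{SYS} is smooth on $[0,t_m(R)]$, but the conclusion of Proposition \ref{PROP:MF} fails there. Also, conservation of $\|\phi_j\|_{L^2}$ gives
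\[
\sup_t\|\phi_jz_j\|_{H^{-\eps}}\le\sqrt m\,e^{-\eps m^2}\|z_j(0)\|_{L^2}\longrightarrow0
\]
in probability.

It remains to identify $v$. We have
\[
2mt_m(\tau)-\tau_*=\tau+\log|\zeta_m\ft v_0(0)|,
\]
and the variables $\log|\zeta_m|$ are tight. Proposition \ref{PROP:inst}, applied for each fixed $v_0$, and dominated convergence finish the proof.
\end{proof}

Take $\tau=-\log|\zeta_m\ft v_0(0)|$, which is a tight family. For every $k$ and all large $m$, Theorem \ref{THM:4} gives
\begin{equation}\label{drop}
\PP\Big(\text{for some }t\in(0,\tfrac1k),\ u_m\text{ exists on }[0,t]\text{ and }|\ft u_m(t,0)|<\tfrac12|\ft u_m(0,0)|\Big)>1-2^{-k}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{THM:2}]
Let $v_0=\bP_ku_0$. Set $Q^{(k)}=Q_m$, with $m>k$ so large that $Q_m\le\eps_k$ and \eqref{drop} holds. By the Borel--Cantelli lemma, almost surely, for all large $k$ the $k$th solution has zero mode of modulus less than $\frac12|g_0|$ at some time $t_k<\frac1k$. Its initial zero mode is $g_0\ne0$. So \eqref{crit} fails along every subsequence.
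\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}]
Let $O_k$ be the set of $\chi\in\mathfrak M$ for which there is a dyadic $N\ge k$ such that \eqref{drop} holds for each of the solutions to \eqref{NLS} and \eqref{NLSN} with data $\bP_N\chi u_0$.

The condition inside \eqref{drop} is open in the finite-dimensional data. By Fatou's lemma, $O_k$ is open.

Finitely supported $\chi_0$ with $\chi_0(0)>0$ are dense in $\mathfrak M$. Given one, take $v_0=\chi_0u_0$ and $\chi=\chi_0+Q_m$. For large $m$, this $\chi$ lies in $\mathfrak M$, is close to $\chi_0$, and the solution to \eqref{NLS} with data $\chi u_0$ satisfies \eqref{drop}. For large $N$, we have $\bP_N\chi=\chi$. Convergence of the Galerkin approximations and Fatou's lemma then give $\chi\in O_k$. So $O_k$ is dense.

For $\chi\in\bigcap_kO_k$, the Borel--Cantelli lemma shows that \eqref{crit} fails almost surely for both schemes. Finally, the sets $\{\sum_n\chi(n)^2\jb n^{-d}>k\}$ are open and dense in $\mathfrak M$. On their intersection, $\chi u_0\notin H^s$ almost surely.
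\end{proof}

\appendix
\section{On the isotropic data below $H^{-1}$}\label{SEC:A}

We prove Theorem \ref{THM:3}. We combine the small dispersion approximation of \cite{CCT} with a central limit theorem as in \cite{LLOT}. Let
\[
M=\sum_{\jb n\le N}\jb n^{-2\al}\sim N^{-2s},\qquad X=M^{-\frac12}\bP_Nu_0,\qquad\Lambda=\max(1,N^{-\al}).
\]
Since $s<-1$, the number $\epsilon=N^2/M$ decays like a power of $N$. Write $u_N(t)=\sqrt M\,U(Mt)$ and $\D=\nabla/N$. Then
\[
i\dd_\tau U+\epsilon\D^2U=\s\NN(U),\qquad U(0)=X.
\]

\smallskip\noindent
$\bullet$ {\bf Step 1: reduction to an ODE.}
Expand formally $U=\sum_j\epsilon^jU_j$, with $U_j=e^{-i\s\tau|X|^2}P_j$ and $P_0=X$. For $j\ge1$, we have $P_j(0)=0$, and $\dd_\tau P_j+2i\s X\Re(\cj XP_j)$ is determined by the preceding terms. The real-linear map $P\mapsto iX\Re(\cj XP)$ has square zero. Hence each $P_j$ is a fixed polynomial in $\tau$, the functions $\D^aX$, and their conjugates.

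Fix $J$. With probability tending to $1$, we have $\|X\|_{L^\infty}^2\le C\log N$, and $\|\D^aX\|_{L^\infty}\le\log N$ for the finitely many $a$ that occur. This follows from Gaussian tails on a polynomial net. Let $h=U-\sum_{j\le J}\epsilon^jU_j$. In the equation for each derivative of $h$, the top order potential is $O(\log N)$, with a constant independent of $J$. Gronwall's inequality on $0\le\tau\le1$ and induction on the order of the derivative give
\[
\|h\|_{L^\infty H^d}\le N^{C_3}\big(\epsilon^{J+1}+\|h\|_{L^\infty H^d}^2+\|h\|_{L^\infty H^d}^3\big)
\]
for $N\ge N_0(J)$, with $C_3$ independent of $J$. For $J$ large, a continuity argument shows that $U$ exists on $[0,1]$ and $\sqrt M\|h\|_{L^\infty H^d}\to0$.

The variable $\sqrt M\int U_j(1,x)\,dx$ has mean zero, because multiplying all $g_n$ by a phase multiplies it by the same phase. By the Gaussian Poincar\'e inequality and Plancherel's identity, its variance is $O_j(\max_{\jb n\le N}\jb n^{-2\al})=O_j(\Lambda^2)$. Hence, in probability,
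\[
\ft u_N(M^{-1},0)=\sqrt M\int Xe^{-i\s|X|^2}dx+o(\Lambda)=\sum_{l\ge0}c_lI_l+o(\Lambda),
\]
where
\[
I_l=\sqrt{\frac M{l!(l+1)!}}\int:\!|X|^{2l}X\!:dx,\qquad\sum_l|c_l|^2=1.
\]
Here $I_0=g_0$, $c_0=(1+i\s)^{-2}$, and $c_1=-\sqrt2\,i\s(1+i\s)^{-3}\ne0$. The $I_l$ are orthogonal, and
\[
\E|I_l|^2=M\int\mathcal C^{2l+1}dx,\qquad\mathcal C=M^{-1}\sum_{\jb n\le N}\jb n^{-2\al}e_n.
\]
The function $\mathcal C$ is real and $|\mathcal C|\le1$.

\smallskip\noindent
$\bullet$ {\bf Step 2: the case $\al>0$.}
By the Hausdorff--Young inequality, uniformly in $l\ge1$,
\[
\E|I_l|^2\le M\|\mathcal C\|_{L^3}^3\le\Big(M^{-1}\sum_{\jb n\le N}\jb n^{-3\al}\Big)^2\longrightarrow0.
\]
Thus $|\ft u_N(M^{-1},0)|\to\frac12|g_0|$ in probability.

\smallskip\noindent
$\bullet$ {\bf Step 3: the case $\al\le0$.}
Now $M\Lambda^{-2}\sim N^d$ and $\int\mathcal C^2\sim\int\mathcal C^3\sim N^{-d}$. So the variances of $I_l/\Lambda$, $l\ge1$, are uniformly bounded, and that of $I_1/\Lambda$ is bounded below. For $1\le j\le2l$, the squared norm of the $j$th contraction for the real or imaginary part of $I_l/\Lambda$ is
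\[
\les_lN^{2d}\int|\mathcal C(x-y)\mathcal C(z-w)|^j\,|\mathcal C(x-z)\mathcal C(y-w)|^{2l+1-j}\le N^{2d}\|\mathcal C\|_{L^2}^6\les N^{-d}.
\]
Here we used Cauchy--Schwarz and the fact that one of the two exponents is at least $2$.

Pass to a subsequence along which all the variances converge. Apply Lemma \ref{LEM:FMT} to $g_0$ and finitely many $I_l/\Lambda$; the remaining sum is uniformly small in $L^2(\Omega)$. We obtain
\[
\big(g_0,\ \Lambda^{-1}\ft u_N(M^{-1},0)\big)\longrightarrow\big(g_0,\ \mathbf 1_{\al=0}\,c_0g_0+c\zeta\big)
\]
in law, where $c>0$ and $\zeta$ is a standard complex Gaussian independent of $g_0$.

In both cases, along a deterministic subsequence,
\[
\lim_{\eta\to0}\limsup_N\PP\Big(\big||\ft u_N(M^{-1},0)|-|g_0|\big|\le\eta\Big)=0.
\]
By Fatou's lemma, \eqref{crit} with $t_N=M^{-1}$ holds with probability zero. This proves Theorem \ref{THM:3}. \qed

\end{document}
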